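# The ionization conjecture for relativistic atoms and molecules

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the ionization conjecture for the full many-electron Hamiltonian with kinetic energy $\sqrt{c^2p^2+c^4}-c^2$. A system of $M$ nuclei of total charge $Z$, with no supercritical cluster, binds at most $Z+CM$ electrons. The constant is universal, and the critical coupling $z/c=2/\pi$ is included. For neutral atoms we also determine the order of all ionization energies and of the outer radii. The proof rests on a variational problem that penalizes fluctuations of local electron numbers.

## 1. Introduction

We use Hartree units. Let $c\in[1,\infty]$ be the speed of light and put
$$T=\sqrt{c^2p^2+c^4}-c^2,\qquad p=-i\nabla,$$
with $T=p^2/2$ if $c=\infty$. Nuclei of real charges $z_k>0$ sit at distinct points $R_1,\dots,R_M$. Put $\mu=\sum_kz_k\delta_{R_k}$, $Z=\sum_kz_k$ and $V=\mu*|\cdot|^{-1}$. The Chandrasekhar Hamiltonian is
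$$H_N=\sum_{i=1}^N\big(T_i-V(x_i)\big)+\sum_{i<j}\frac1{|x_i-x_j|}\quad\text{on }\textstyle\bigwedge^NL^2(\mathbb R^3;\mathbb C^2).$$
It is defined by closing its form on the space $\mathcal Q_N$ of antisymmetric $H^1$ functions. Let $E_N=\inf\operatorname{spec}H_N$ and $E_0=0$. Placing an electron far away shows that $E_{N+1}\le E_N$.

The operator is bounded below only if every $z_k\le2c/\pi$. We assume the following version of this condition.

**(A)** *Every open ball of radius $c^{-1/3}$ contains total nuclear charge at most $2c/\pi$.*

This covers:

- every stable atom;
- every molecule with $Z\le2c/\pi$;
- every molecule with all $z_k\le2c/\pi$ and nuclear distances at least $2c^{-1/3}$, which is $0.39$ Bohr radii at $c=137$;
- every nonrelativistic molecule.

**Theorem 1.** *There is a universal constant $C$ such that, under (A), if $N>Z+CM$, then $E_N=E_{N-1}$ and $H_N$ has no ground state.*

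**Theorem 2.** *Let $M=1$, $R_1=0$, and let $Z\le2c/\pi$ be a positive integer. With a universal constant $C$,*
$$C^{-1}m^{7/3}\le E_{Z-m}-E_Z\le Cm^{7/3}\qquad(m=1,\dots,Z).$$
*The density $\rho$ of every ground state of $H_Z$ satisfies, for all $R>0$,*
$$C^{-1}\min(R^{-3},Z)-C\le\int_{|x|>R}\rho\le C(R^{-3}+R^{-2}).$$

In particular, the radius outside which $m$ electrons lie is of order $m^{-1/3}$ for $1\le m\le Z/C$.

The content of both theorems is their uniformity in the charges and in $c$. We do not compute $C$, and the sharp conjecture $N\le Z+1$ for atoms remains open.

### Previous results

*Relativistic approximate theories.* Chen and Siedentop [3] proved $N<2.56Z$ for the relativistic Thomas–Fermi–Weizsäcker functional and suggested that the excess charge is bounded. Benguria and Siedentop [2] recently proved such a bound for that functional in a specified coupling range. Dall'Acqua and Solovej [4] proved the ionization conjecture for the Hartree–Fock approximation to subcritical Chandrasekhar atoms.

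*The relativistic many-body problem.* To my knowledge, all previous bounds on $N-Z$ for $H_N$ itself grow with $Z$. Lieb proved $N<2Z+M$ [10]; see also [5]. For subcritical atoms, Nam proved $N<1.22Z+O(Z^{1/3})$ [13]. Schulz improved this to $N-Z\le\frac12(\sqrt2-1)Z+O(Z^{1/3})$; see the account in [2, §1]. The errors in the semiclassical analysis [9] are also positive powers of $Z$.

*The nonrelativistic problem.* Asymptotic neutrality was proved in [12] and quantified in [7, 15]. Solovej settled the Hartree–Fock case [16]. A recent OpenAI preprint [14] proves, for $c=\infty$ and $z_k\ge1$, that $E_N<E_{N-1}$ implies $N\le Z+CM$. It also bounds the first ionization energy and the radius of neutral atoms. It leaves open whether ground states can exist at threshold for larger $N$.

Theorems 1 and 2 are new for finite $c$. For $c=\infty$, Theorem 1 gives a short proof of the excess-charge theorem of [14] and also excludes threshold ground states.

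### Method

We add two terms to the energy: a reward for each electron near the nuclei, and a penalty for the range of values that local electron numbers take on the support of the wave function. Two facts then give the result.

1. The penalty can be made to vanish at an energy cost $O(M)$. At distance $r$ from a nucleus there are $O(r^{-3})$ electrons. Fixing their number up to a small multiple of $r^{-3}$ costs $O(r)$, which is summable over dyadic scales.
2. For a near-minimizer of the penalized energy, reward minus penalty is at most $Z$. This follows from the Pauli principle and potential theory.

This replaces the noisy observations, conditional Thomas–Fermi comparisons and induction over scales of [14]. We use no result of that paper, but several features of our argument appeared there first. These are the use of the minimum over all particle numbers, a length scale adapted to the nuclear charge, a bootstrap for the screened potential, the counting of empty annuli, and the outline of Section 7.

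Proposition 7 is a many-body analogue of the Sommerfeld bounds in [1, 16]. The weight $|x|$ in Lemma 10 is due to Benguria and Lieb [10]. Partitions of unity in configuration space were used for this problem in [12].

## 2. Preliminaries

Balls are open, $C$ denotes universal constants, and $a\lesssim b$ means $a\le Cb$. A *state* is a normalized vector in some $\mathcal Q_N$, $N\ge0$. We write $A[\psi]=\langle\psi,A\psi\rangle$, and $\rho_\psi$ is the density of $\psi$. For a configuration $X=(x_1,\dots,x_N)$, put
$$n(\Lambda)=\#\{i:x_i\in\Lambda\},\qquad n_f=\sum_if(x_i)^2.$$
Let $d(x)=\min_k|x-R_k|$.

### Localization

For $c<\infty$, by [11, Theorem 7.12],
$$T[u]=\tfrac12\iint J(h)|u(x+h)-u(x)|^2dx\,dh,\qquad J(h)=\frac{c^3K_2(c|h|)}{2\pi^2|h|^2},$$
where $K_2$ is the modified Bessel function. The measure $P(dh)=\frac13|h|^2J(h)\,dh$ is a probability measure, and
$$\int e^{c|h|/2}P(dh)\le C.\tag{1}$$
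For a Lipschitz function $f$, possibly vector-valued, put
$$\Gamma f(x)=\tfrac12\int J(h)|f(x+h)-f(x)|^2dh.$$
For $c=\infty$ put $P=\delta_0$ and $\Gamma f=\frac12|\nabla f|^2$.

Let $F=(F_a)$ be a finite family of real Lipschitz functions of $X$ with $\sum_aF_a^2=1$. Then the IMS inequality holds:
$$\sum_aH_N[F_a\psi]\le H_N[\psi]+\sum_i(\Gamma_iF)[\psi].\tag{2}$$
Here $\Gamma_i$ acts on $x_i$, and the $F_a$ need not be symmetric. For finite $c$, this follows from the identity
$$\sum_a|F_a\psi-F_a'\psi'|^2=|\psi-\psi'|^2+|F-F'|^2\operatorname{Re}\bar\psi\psi',$$
where primes denote values at the shifted configuration.

If $f$ is $L$-Lipschitz and vanishes outside $\Lambda$, then
$$\sum_i\Gamma f(x_i)\le\tfrac32L^2n^*(\Lambda),\qquad n^*(\Lambda):=n(\Lambda)+\int n(\Lambda-h)P(dh).\tag{3}$$

Let $g(a)=\cos(\pi a/2)$ for $|a|\le1$ and $g(a)=0$ otherwise. The vector $(g(a-j))_{j\in\mathbb Z}$ has norm one and is $\frac\pi2$-Lipschitz in $a$.

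### A one-body estimate

Write $\operatorname{Tr}A_-=-\inf_{0\le\gamma\le1}\operatorname{Tr}A\gamma$. This is convex and subadditive in $A$, and $\operatorname{Tr}(fAf)_-\le\operatorname{Tr}A_-$ for real $|f|\le1$. We use the inequalities of Daubechies [6] and of Frank, Lieb and Seiringer [8]: for $U\ge0$,
$$\operatorname{Tr}(T-U)_-\lesssim\int\big(U^{5/2}+c^{-3}U^4\big),\qquad\operatorname{Tr}\Big(|p|-\frac2{\pi|x|}-U\Big)_-\lesssim\int U^4.\tag{4}$$

**Lemma 3.** *If $0\le\zeta\le2c/\pi$, $t>0$ and $\lambda\ge t^{-2}$, then*
$$\operatorname{Tr}\big(T-(\zeta/|x|+\lambda)1_{|x|<t}\big)_-\lesssim t^3\big((\lambda+\zeta/t)^{5/2}+c^{-3}\lambda^4\big).$$

*Proof.* Put $a=\min\{c,\max(\pi\zeta/2,\sqrt\lambda)\}$. Since $a\le c$, we have $T\ge a|p|-a^2$.

Take a $Ca$-Lipschitz partition $f_1^2+f_2^2=1$ with $f_1=1$ on $B(0,1/a)$ and $f_1=0$ outside $B(0,2/a)$. By (1) and (3), its localization error is at most $L(x)=Ca^2e^{-a|x|/2}$. So the operator is at least $f_1A_1f_1+f_2A_2f_2$, where
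$$A_1=a\Big(|p|-\frac2{\pi|x|}\Big)-Ca^21_{|x|<2/a}-\lambda1_{|x|<t},\qquad A_2=T-U_2-\lambda1_{|x|<t},$$
and $U_2=L+\zeta|x|^{-1}1_{1/a\le|x|<t}\lesssim c^2$. By (4), the trace is
$$\lesssim a^2+\zeta^{5/2}t^{1/2}+t^3\big(\lambda^{5/2}+a^{-3}\lambda^4\big).$$
Finally, $a^{-3}\lambda^4\le\lambda^{5/2}+c^{-3}\lambda^4$, and $a^2\lesssim\lambda+\zeta^2\lesssim t^3(\lambda+\zeta/t)^{5/2}$ because $\lambda\ge t^{-2}$. ∎

Localize into small disjoint balls around the nuclei and their complement. Lemma 3 and (4) then give
$$\operatorname{Tr}(T-V-U+\varepsilon)_-<\infty\tag{5}$$
for every $\varepsilon>0$ and every bounded, compactly supported $U$.

## 3. The penalized functional

We will choose small parameters $\tau,\eta,r_0$, in this order, with $\tau<\frac12$ and $r_0\le\eta\le\tau/1000$. Until they are fixed in Section 5, all constants are independent of them.

### The length scale

Define
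$$r(x)=\min\{r>0:r^3\mu(\bar B(x,r))\ge\tau\},\qquad\ell=\tfrac1{100}\max(r,c^{-1/2}),\qquad e=\ell^{-4}+\ell^{-1}.$$
The function $r$ is $1$-Lipschitz and $r\ge\max\{d,(\tau/Z)^{1/3}\}$. So $\ell$ is $\frac1{100}$-Lipschitz and $\ell\ge d/100$. We often use that $\ell$ is comparable to $\ell(x)$ on $B(x,10\ell(x))$.

By definition, $\mu(B(x,r(x)))\le\tau r(x)^{-3}$. Together with (A), this gives
$$\mu\big(B(x,100\ell(x))\big)\le\min\{\ell(x)^{-3},2c/\pi\}.\tag{6}$$
Indeed, if $100\ell(x)>c^{-1/3}$, then $100\ell(x)=r(x)$ and $\tau r^{-3}\le\tau c$. Otherwise (A) applies. In the case $100\ell(x)=c^{-1/2}$, note also that $2c/\pi\le\ell(x)^{-3}$.

The *inner region* is the compact set $I=\{\ell\le r_0\}$. If it is nonempty, then $c\ge\tau^{-2}$. Also $r\ge(\tau/c)^{1/3}$ by (A). Hence, if $I\neq\emptyset$, we have everywhere
$$\ell=r/100,\qquad\mu\big(B(x,100\ell(x))\big)\le\tau\ell(x)^{-3},\qquad c\ge\tau(100\ell)^{-3}.\tag{7}$$

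Choose disjoint balls $A_j=\bar B(y_j,r_j)$, $r_j=r(y_j)$, successively, each with radius at most twice the infimum of the radii still available. Each contains a nucleus, so the process stops after at most $M$ steps. Let $j(x)$ be the first index for which $A_j$ meets $\bar B(x,r(x))$. Then $r_{j(x)}\le2r(x)$, so
$$r(x)\le|x-y_{j(x)}|+r_{j(x)}\le5r(x).\tag{8}$$

### Cells

Choose a maximal family of points $x_\alpha\in I$ for which the balls $B(x_\alpha,t_\alpha/10)$ are disjoint, where $\ell_\alpha=\ell(x_\alpha)$ and $t_\alpha=\eta\ell_\alpha$. The *cells* $B_\alpha=B(x_\alpha,t_\alpha)$ have bounded overlap, and the balls of half their radii cover $I$.

There are therefore $C/t_\alpha$-Lipschitz functions $\chi_\alpha\ge0$, vanishing outside $B_\alpha$, such that $U:=\sum_\alpha\chi_\alpha^2\le1$ and $U=1$ on $I$. By (8), at most $C\eta^{-3}M$ cells have $\ell_\alpha$ in any one dyadic interval. Thus
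$$\sum_\alpha\ell_\alpha\lesssim\eta^{-3}Mr_0.\tag{9}$$

### The functional

Put $n_\alpha=n_{\chi_\alpha}$, $n_{\rm in}=\sum_\alpha n_\alpha$ and $\sigma_\alpha=t_\alpha^3(\tau\ell_\alpha^{-4})^{3/2}$. Let $\operatorname{osc}_\psi n_\alpha$ be the essential supremum minus the essential infimum of $n_\alpha$ on $\{X:\psi(X)\ne0\}$. Define
$$W(\psi)=\sum_\alpha(\operatorname{osc}_\psi n_\alpha-\sigma_\alpha)_+,\qquad W(0)=0.$$
Multiplying $\psi$ by a function does not increase $W$. Neither does fixing one electron at a point $y$, for almost every $y$, since this shifts each $n_\alpha$ by a constant.

Fix $\varepsilon>0$; no constant will depend on it. For $\beta\in\{0,1\}$ and $\psi\in\mathcal Q_N$, put
$$\mathcal F_\beta(\psi)=(H_N+\varepsilon N-\beta n_{\rm in})[\psi]+\beta W(\psi)\|\psi\|^2.$$
Its infimum $\mathcal E_\beta$ over states of all particle numbers is finite by (5). The *excess energy* is
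$$D_\beta(\psi)=\mathcal F_\beta(\psi)-\mathcal E_\beta\|\psi\|^2\ge0.$$

### Potentials

Obtain $\tilde\mu$ from $\mu$ by spreading each $z_k$ uniformly over $B(R_k,\ell(R_k))$, and let $\tilde V\le V$ be its potential. Define the following functions of the configuration:
$$\varphi(y)=V(y)-\varepsilon-\sum_i\frac1{|y-x_i|},\qquad\tilde\varphi(y)=\tilde V(y)-\varepsilon-\sum_i\frac1{|y-x_i|}.$$
Only nuclei within $2\ell(y)$ of $y$ contribute to $V(y)-\tilde V(y)$. Let $\Phi_x$ be the average of $\tilde\varphi$ over the shell $\{\ell(x)/2<|y-x|<\ell(x)\}$.

By (6), $\tilde\mu\lesssim\ell^{-6}$, so $\Delta\tilde\varphi\ge-C\ell^{-6}$. Write $\ell=\ell(x)$ and $e=e(x)$. If $\omega$ is a radial probability density supported in $\bar B(0,s)$ with $s\le\ell/2$, it follows that
$$\tilde\varphi(x)-Cs^2\ell^{-6}\le(\tilde\varphi*\omega)(x)\le\Phi_x+Ce.\tag{10}$$
An electron in $B(x,\ell/4)$ has potential at least $4/\ell$ at $x$, and shell average at most $2/\ell$. Hence also
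$$\tilde\varphi(x)\le\Phi_x+Ce-\frac2\ell\,n\big(B(x,\ell/4)\big).\tag{11}$$

## 4. Universal screening bounds

In this section $D=D_\beta$, for either value of $\beta$.

### Removing an electron

Let $f\ge0$ be bounded and Lipschitz, let $K>0$, and put
$$G=\big(n_f+(\sqrt K-\sqrt{n_f})_+^2\big)^{-1/2}.$$
Then $G^2=1/n_f$ where $n_f\ge K$, and $1/K\le G^2\le2/K$ elsewhere. For a state $\psi\in\mathcal Q_N$, $N\ge1$, define
$$\psi_y=\sqrt Nf(y)\,(G\psi)(y,\cdot)\in\mathcal Q_{N-1}.$$
Integrals over $y$ include the spin sum. For a symmetric function $A(y;\cdot)$ of the remaining positions,
$$\int A(y)[\psi_y]\,dy=\Big(G^2\sum_if(x_i)^2A(x_i;X\setminus x_i)\Big)[\psi].\tag{12}$$
In particular $\int\|\psi_y\|^2dy\le1$, with equality if $n_f\ge K$ wherever $\psi\neq0$.

**Lemma 4.** *We have*
$$\int\big(D(\psi_y)-\varphi(y)[\psi_y]\big)dy\le D(\psi)+\beta\sup_{f\ne0}U+\frac CK\sum_i\Gamma f(x_i)[\psi].\tag{13}$$
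*Suppose moreover that $f\le1$ is $C/t$-Lipschitz and vanishes outside $B=B(x,t)$, where $t\le\ell(x)$. Put*
$$v(x,t)=\sum_{|R_k-x|<4\ell(x)}\frac{z_k}{t+|x-R_k|}.$$
*Then, for $\lambda\ge\max\{t^{-2},v(x,t)\}$,*
$$\int\big(D(\psi_y)+(\lambda-\tilde\varphi(y))[\psi_y]\big)dy\le D(\psi)+\sup_BU+\frac CK\Big(\frac{n^*(B)[\psi]}{t^2}+t^3\big(\lambda^{5/2}+c^{-3}\lambda^4\big)\Big).\tag{14}$$

*Proof.* Apply (2) with $F_0=G(\sqrt K-\sqrt{n_f})_+$ and $F_i=Gf(x_i)$. The vector $F$ is the normalization of a vector of length at least $\sqrt{K/2}$. That vector is a $\sqrt2$-Lipschitz function of $(f(x_1),\dots,f(x_N))$. Hence $\Gamma_iF\lesssim K^{-1}\Gamma f(x_i)$.

Let $\gamma$ be the one-particle density matrix of $G\psi$. Then
$$\sum_{i\ge1}(H_N+\varepsilon N-\beta n_{\rm in})[F_i\psi]=\operatorname{Tr}(fTf\gamma)+\int\big(H_{N-1}+\varepsilon(N-1)-\beta n_{\rm in}-\varphi(y)-\beta U(y)\big)[\psi_y]\,dy.$$
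Now use $W(\psi_y)\le W(\psi)$, $W(F_0\psi)\le W(\psi)$ and $D(F_0\psi)\ge0$. This gives (13), with the additional nonnegative term $\operatorname{Tr}(fTf\gamma)$ on the left.

For (14), keep that term. By the Pauli principle, $0\le\gamma\le\|G\psi\|^2\le2/K$. So it suffices to show
$$\operatorname{Tr}\big(f(T-V+\tilde V-\lambda)f\big)_-\lesssim t^3(\lambda^{5/2}+c^{-3}\lambda^4).$$
On $B$, the nuclei outside $B(x,2t)$ contribute at most $3v(x,t)$ to $V-\tilde V$. Those inside have total charge $\zeta\le\min\{2c/\pi,3tv(x,t)\}$, and their potential is a convex combination of the functions $\zeta/|y-R_k|$. For each of them, $B\subset B(R_k,3t)$. Convexity and Lemma 3 give the claim. ∎

### Adding two electrons

Fix a real, radial, normalized $\xi\in C_c^\infty(B(0,\frac12))$. Put $\xi_s=s^{-3/2}\xi(\cdot/s)$ and $\omega_s=\xi_s^2$.

**Lemma 5.** *Let $s\le\ell(y)$, and suppose that $\psi\in\mathcal Q_N$ vanishes whenever an electron lies in $B(y,s)$. Then*
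$$(\tilde\varphi*\omega_s)(y)[\psi]\le\tfrac12D(\psi)+C\big(s^{-2}+s^{-1}+e(y)\big)\|\psi\|^2.$$

*Proof.* Wedge $\psi$ with the two spin states of $\xi_s(\cdot-y)$, obtaining $\psi'$ with the same norm. These orbitals were unoccupied, so the one-particle density matrix increases by $\|\psi\|^2$ times the projection onto them. There are no exchange terms with the old electrons, because the supports are disjoint. Since $T\le p^2/2$, the expectation of $H_N+\varepsilon N$ increases by at most
$$-2(\tilde\varphi*\omega_s)(y)[\psi]+C(s^{-2}+s^{-1})\|\psi\|^2.$$
The expectation of $n_{\rm in}$ does not decrease. The penalty $W$ increases by at most twice the number of cells meeting $B(y,s)$. That number is zero unless $\ell(y)\le2r_0$, and then it is $\lesssim\eta^{-3}\lesssim e(y)$. Now use $D(\psi')\ge0$. ∎

### The bootstrap

The next lemma controls the nonlocal part of $n^*$.

**Lemma 6.** *Let $a,b\ge0$. Suppose that $n(B(y,\ell(y)/20))[\psi]\le\ell(y)(ae(y)+b)$ for all $y$. Then $n^*(B(x,3\ell(x)))[\psi]\lesssim\ell(x)(ae(x)+b)$ for all $x$.*

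*Proof.* If $|h|\le\ell(x)$, cover $B(x-h,3\ell(x))$ by $C$ balls from the hypothesis.

If $|h|>\ell(x)$ and $c<\infty$, put $q=100c|h|$, so that $q\ge\max(c^{1/2},100|h|)$. At $x$ and on the shifted ball we have $(100q)^{-1}\le\ell\le q$. The shifted ball is thus covered by $Cq^6$ balls from the hypothesis. Since $\ell e=1+\ell^{-3}$, its expected electron number is $\lesssim q^9\ell(x)(ae(x)+b)$. Integrate over $h$ using (1). ∎

**Proposition 7.** *For every state $\psi$ and every $x$,*
$$\tilde\varphi(x)[\psi]\le Ce(x)+D(\psi),\tag{15}$$
$$n^*\big(B(x,3\ell(x))\big)[\psi]\lesssim\ell(x)\big(e(x)+D(\psi)\big).\tag{16}$$

*Proof.* For $S\ge1$, let $\mathrm H(S,\kappa)$ be the statement
$$\Phi_x[\psi]\le Se(x)+\kappa D(\psi)\quad\text{for all states }\psi\text{ and all }x.$$
Since $\Phi_x\lesssim Z/\ell(x)$, the statement $\mathrm H(S,\frac12)$ holds for all $S\ge C(1+Z)$. Assume $\mathrm H(S,\kappa)$ with $\frac12\le\kappa\le1$. Fix a state $\psi$, and write $\ell=\ell(x)$, $e=e(x)$, $D=D(\psi)$.

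*Step 1: electron numbers.* We claim that
$$n^*(B(x,3\ell))[\psi]\lesssim\ell(Se+D).\tag{17}$$
We may assume $N\ge1$. Let
$$Q=\sup_x\frac{n(B(x,\ell/20))[\psi]}{\ell(Se+D)},$$
which is at most $N$. Take $t=\ell/10$ and $f$ as in (14), with $f=1$ on $B(x,\ell/20)$. For $y\in B(x,t)$, (11) and $\mathrm H(S,\kappa)$ give
$$D(\psi_y)-\tilde\varphi(y)[\psi_y]\ge(n_f/\ell-CSe)[\psi_y].$$
By (12), $\int n_f[\psi_y]\,dy\ge n_f[\psi]-K-1$.

Apply (14) with $\lambda=100(\ell^{-2}+\ell^{-4})$ and $K=K_0\ell e$, where $K_0\ge1$. We have $\lambda\lesssim c^2$, $t^3\lambda^{5/2}\lesssim\ell e^2$, $\sup_BU\le e$ and $\ell^2e\ge1$. Therefore
$$n_f[\psi]\lesssim\ell\big((K_0+S)e+D\big)+K_0^{-1}n^*(B(x,t))[\psi].$$
By Lemma 6, $Q\le CK_0+CQ/K_0$. A large universal $K_0$ gives $Q\le C$, and Lemma 6 gives (17).

*Step 2: improving $S$.* Define $s$ by $s^3=S^{-6/5}\ell^2/e$. For $S$ large, $s\le\ell/10$. Also $s^{-2}+s^{-1}\le2S^{4/5}e$.

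For $y\in B(x,\ell)$, take a $1/s$-Lipschitz cutoff $f$ equal to $1$ on $B(y,s)$ and to $0$ outside $B(y,2s)$. Put
$$\vartheta=\tfrac\pi2\min\Big\{1,\sum_if(x_i)\Big\},\qquad\psi_1=\psi\cos\vartheta,\qquad\psi_2=\psi\sin\vartheta.\tag{18}$$
Then $\|\psi_2\|^2\le n(B(y,2s))[\psi]$. By (2) and (3),
$$D(\psi_1)+D(\psi_2)\le D+Cs^{-2}n^*(B(y,2s))[\psi].$$
Estimate $(\tilde\varphi*\omega_s)(y)$ on $\psi_1$ by Lemma 5, and on $\psi_2$ by (10) and $\mathrm H(S,\kappa)$. Using $\kappa\ge\frac12$ and (10) again, we get
$$\tilde\varphi(y)[\psi]\le\kappa D+CS^{4/5}e+CSe\,n^*(B(y,2s))[\psi].$$
Average over the shell defining $\Phi_x$. By Fubini's theorem and (17), the last term contributes at most
$$CSe\,(s/\ell)^3\,\ell(Se+D)=CS^{-1/5}(Se+D).$$
Hence $\mathrm H(CS^{4/5},\kappa+CS^{-1/5})$ holds.

*Step 3: iteration.* Choose a large universal $S_*$ such that $CS^{4/5}\le S/2$ for $S\ge S_*$, and $C\sum_{j\ge0}(2^jS_*)^{-1/5}\le\frac12$. Start from $\mathrm H(2^jS_*,\frac12)$ with $j$ large and halve $S$ repeatedly. The coefficient $\kappa$ never exceeds $1$, and we reach $\mathrm H(S_*,1)$. Now (11) gives (15), and (17) gives (16). ∎

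## 5. The inner region

The following is the central estimate.

**Proposition 8.** *There are universal $\tau,\eta,r_*$ with the following property. If $r_0\le r_*$ and $\psi$ is a state with $D_1(\psi)\le1$, then*
$$n_{\rm in}[\psi]-W(\psi)\le Z.$$
*If $M=1$ and $I\ne\emptyset$, the right side can be replaced by $Z-r_0^{-3}/C$.*

*Proof.* We may assume $I\ne\emptyset$, so (7) holds. Write $D=D_1$. Let $k_\alpha$ be the essential infimum of $n_\alpha$ on $\{\psi\ne0\}$, and put
$$m_\alpha=\min\{n_\alpha[\psi],\,k_\alpha+\sigma_\alpha\}.$$
Then $n_{\rm in}[\psi]-W(\psi)\le\sum_\alpha m_\alpha$, so it suffices to bound this sum.

*Step 1: dense and sparse cells.* Fix $\alpha$ and write $\ell=\ell_\alpha$, $t=t_\alpha$. Put $v_\alpha=v(x_\alpha,t)$, which is at most $\eta^{-1}\ell^{-4}$. By (15), there is a universal $C_0\ge1$ such that
$$\tilde\varphi(y)[\psi']\le C_0\ell^{-4}\|\psi'\|^2+D(\psi')\quad\text{for all }\psi'\text{ and all }y\in B(x_\alpha,\ell).\tag{19}$$
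Let $v_\alpha+\tau\ell^{-4}\le\lambda\le v_\alpha+3C_0\ell^{-4}$. If $r_*$ is small in terms of $\tau$ and $\eta$, then, using (7),
$$\max(8,t^{-2})\le\lambda\le c^2,\qquad t^{-2}\ell^{-3}\le t^3\lambda^{5/2}.$$
Also $n^*(B_\alpha)[\psi]\lesssim\ell^{-3}$ by (16).

If $k_\alpha>0$, apply (14) with $f=\chi_\alpha$ and $K=k_\alpha$. Then $\int\|\psi_y\|^2dy=1$, and the right side of (14) is at most $2+Ct^3\lambda^{5/2}/k_\alpha$. Hence, for a universal $C_1\ge1$,
$$k_\alpha\ge C_1t^3\lambda^{3/2}\quad\Longrightarrow\quad\int\big(\tilde\varphi(y)[\psi_y]-D(\psi_y)\big)dy\ge\frac\lambda2.\tag{20}$$
For the largest allowed $\lambda$, this conclusion contradicts (19). Thus every cell satisfies
$$m_\alpha\lesssim t_\alpha^3(v_\alpha+\ell_\alpha^{-4})^{3/2}.$$
Call a cell *dense* if $k_\alpha\ge C_1t_\alpha^3(v_\alpha+\tau\ell_\alpha^{-4})^{3/2}$, and *sparse* otherwise. A sparse cell satisfies
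$$m_\alpha\lesssim t_\alpha^3(v_\alpha+\tau\ell_\alpha^{-4})^{3/2}.$$

Let $\sum'$ denote the sum over the cells meeting a ball $B(x,s)$, where $\eta\ell(x)\le s\le\ell(x)$. These cells lie in $B(x,4s)$, so $\sum't_\alpha^3\lesssim s^3$. For $y$ in such a cell,
$$v_\alpha\le\sum_{|R_k-x|<10\ell(x)}\frac{z_k}{|y-R_k|}.$$
Bounded overlap, Minkowski's inequality in $L^{3/2}(B(x,4s))$ and (7) give $\sum't_\alpha^3v_\alpha^{3/2}\lesssim(\tau\ell(x)^{-3}s)^{3/2}$. Consequently
$${\sum}'m_\alpha\lesssim\Big(\frac s{\ell(x)}\Big)^{3/2}\ell(x)^{-3},\qquad{\sum_{\rm sparse}}'\,m_\alpha\lesssim\tau^{3/2}\ell(x)^{-3}.\tag{21}$$

*Step 2: the potential is positive near dense cells.* Scale $\chi_\alpha^2\rho_\psi$ down to mass $m_\alpha$ and convolve it with the uniform probability density on $B(0,t_\alpha)$. Call the result $\rho_\alpha$, and put $\rho'=\sum_\alpha\rho_\alpha$. Let $\mathcal K$ be the union of the balls $\bar B(x_\alpha,2t_\alpha)$ over all dense cells. We claim that, if $\eta$ is small in terms of $\tau$,
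$$\tilde V-\rho'*|\cdot|^{-1}\ge\frac\tau8\ell^{-4}\quad\text{on }\mathcal K.\tag{22}$$

Let $\alpha$ be dense, keep the notation of Step 1, and let $x\in\bar B(x_\alpha,2t)$. Put $s=\eta^{4/5}\ell$, and let $\Theta$ be the average of $\tilde\varphi$ over $B(x,s)$.

For $y\in B_\alpha$, the ball $B(y,s+3t)$ contains $B(x,s)$. The remainder occupies the volume fraction $\delta=1-s^3/(s+3t)^3\le9\eta^{1/5}$. Apply the first inequality of (10) to $B(y,s+3t)$, and use (19) on the remainder. This gives
$$\tilde\varphi(y)[\psi_y]-D(\psi_y)\le(1-\delta)\Theta[\psi_y]+C\eta^{1/5}\ell^{-4}\|\psi_y\|^2.$$
Removing one electron raises $\Theta$ by at most $3/(2s)\lesssim\eta^{1/5}\ell^{-4}$. Integrating over $y$ and using (12) and (20), we find
$$(1-\delta)\Theta[\psi]\ge(\tau/2-C\eta^{1/5})\ell^{-4}.$$
So $\Theta[\psi]\ge\frac\tau4\ell^{-4}$ for small $\eta$.

Now $\tilde V(x)$ is at least the average of $\tilde V$ over $B(x,s)$. Suppose a cell $B_{\alpha'}$ misses $B(x,s)$. By Newton's theorem, the potential of $\rho_{\alpha'}$ at $x$ is then at most the average over $B(x,s)$ of the potential of $\chi_{\alpha'}^2\rho_\psi$. By (21), the other cells together have potential at most
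$$Ct^{-1}(s/\ell)^{3/2}\ell^{-3}=C\eta^{1/5}\ell^{-4}$$
at $x$. The left side of (22) is therefore at least $\Theta[\psi]-C\eta^{1/5}\ell^{-4}$. This proves (22).

*Step 3: balance of charge.* Let $\nu\ge0$ be the equilibrium measure of $\mathcal K$, with $\nu=0$ if $\mathcal K=\emptyset$. It is supported in $\mathcal K$. Its potential $w$ satisfies $0\le w\le1$, and $w=1$ in the interior of $\mathcal K$. Put $u=1-w$. Integrating (22) against $\nu$ gives
$$\sum_\alpha m_\alpha=\int w\rho'+\int u\rho'\le Z-\int u\,d\tilde\mu-\frac\tau8\int\ell^{-4}d\nu+\int u\rho'.\tag{23}$$
Define
$$u^*(x)=\sup_{B(x,\ell(x))}u,\qquad\Sigma=\int\ell^{-6}u^*\,dx<\infty.$$
Only sparse cells contribute to $\int u\rho'$. On the support of $\rho_\alpha$, the function $u$ is bounded by the average of $u^*$ over $B(x_\alpha,\ell_\alpha/2)$. So (21), with $s=\ell(x)$, gives
$$\int u\rho'\lesssim\tau^{3/2}\Sigma.\tag{24}$$

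We next prove
$$\tau\Sigma\lesssim\int u\,d\tilde\mu+\tau\int\ell^{-4}d\nu.\tag{25}$$
Let $\tilde\mu_j$ be the part of $\tilde\mu$ that comes from the nuclei in $A_j$. Its mass $\zeta_j$ is at least $\tau r_j^{-3}$, and $\sum_j\tilde\mu_j\le\tilde\mu$. Its potential is at most $3\zeta_j/\ell$, because a smeared unit charge at $R_k$ has potential at most $3/(\ell(R_k)+|y-R_k|)\le3/\ell(y)$ at $y$.

Fix $x$, and put $j=j(x)$ and $\Omega_x=B(x,20r(x))$. The function $u+(1_{\Omega_x}\nu)*|\cdot|^{-1}$ is nonnegative and harmonic in $\Omega_x$. By (8), the ball $B(x,10r(x))$ contains the support of $\tilde\mu_j$. Harnack's inequality therefore gives
$$u^*(x)\lesssim\frac1{\zeta_j}\int u\,d\tilde\mu_j+\int_{\Omega_x}\ell^{-1}d\nu.$$
Multiply by $\tau\ell(x)^{-6}$ and integrate over $x$. For the first term, (8) gives
$$\tau\int_{j(x)=j}\ell(x)^{-6}dx\lesssim\tau r_j^{-3}\le\zeta_j.$$
For the second, $y\in\Omega_x$ implies $41r(x)\ge|x-y|+r(y)$. Hence $\int_{\{x:y\in\Omega_x\}}\ell(x)^{-6}dx\lesssim\ell(y)^{-3}$. This proves (25).

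Combining (23)–(25),
$$\sum_\alpha m_\alpha\le Z-(C^{-1}\tau-C\tau^{3/2})\Sigma.$$
Fix $\tau$ so that the bracket is positive. Then fix $\eta$ as in Step 2 and $r_*$ as in Step 1. This proves the first assertion.

If $M=1$ and $R_1=0$, then $\mathcal K\subset B(0,200r_0)$, so $w\le200r_0/|x|$. On the shell $400r_0\le|x|\le800r_0$ we have $u\ge\frac12$. There also $\ell\le10r_0$, because $I\neq\emptyset$. Thus $\Sigma\gtrsim r_0^{-3}$. ∎

From now on $\tau$, $\eta$ and $r_*$ are fixed universal constants.

**Proposition 9.** *If $r_0\le r_*$, every state satisfies*
$$n(I)[\psi]\le Z+CM\big(1+D_0(\psi)\big).$$
*If $M=1$ and $I\ne\emptyset$, then $Z$ can be replaced by $Z-r_0^{-3}/C$.*

*Proof.* For a family of integers $\mathbf j=(j_\alpha)$, put
$$F_{\mathbf j}=\prod_\alpha g(2n_\alpha/\sigma_\alpha-j_\alpha).$$
These functions are symmetric, only finitely many are nonzero, and $\sum_{\mathbf j}F_{\mathbf j}^2=1$. By construction, $W(F_{\mathbf j}\psi)=0$.

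The vector $F$ is a tensor product of unit vectors with nonnegative entries. The inequality $1-\prod a_\alpha\le\sum(1-a_\alpha)$, applied to their inner products, gives
$$|F(X)-F(X')|^2\le\pi^2\sum_\alpha\sigma_\alpha^{-2}|n_\alpha(X)-n_\alpha(X')|^2.$$
By (3), (16) and (9), the localization error is at most
$$C\sum_\alpha\frac{n^*(B_\alpha)[\psi]}{\sigma_\alpha^2t_\alpha^2}\lesssim\sum_\alpha\ell_\alpha^4\big(\ell_\alpha^{-3}+\ell_\alpha D_0(\psi)\big)\lesssim M\big(1+D_0(\psi)\big).$$
Hence
$$\mathcal E_1\le\sum_{\mathbf j}\mathcal F_1(F_{\mathbf j}\psi)\le\mathcal E_0-n_{\rm in}[\psi]+CM\big(1+D_0(\psi)\big).$$
On the other hand, take a state $\psi'$ with $D_1(\psi')\le1$. Proposition 8 gives
$$\mathcal E_1+1\ge\mathcal F_1(\psi')\ge\mathcal E_0-Z,$$
with the stated improvement for atoms. Compare the two bounds and use $n(I)\le n_{\rm in}$. ∎

## 6. The outer region and the proof of Theorem 1

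From here on $\beta=0$ and $D=D_0(\psi)$. We write $O(D)$ for a term bounded by a multiple of $D$. The multiple may depend on the nuclei and on the sets considered, but not on $\psi$ or $\varepsilon$.

Since $\ell\ge d/100$ and $V-\tilde V\le\ell^{-3}/d$, Proposition 7 gives, for every state,
$$\varphi(x)[\psi]\le C\big(d(x)^{-4}+d(x)^{-1}\big)+D,\tag{26}$$
$$n^*\big(B(x,d(x)/100)\big)[\psi]\lesssim1+d(x)^{-3}+\ell(x)D.\tag{27}$$
We will use the dyadic partition $g_j(x)=g(\log_2|x|-j)$.

**Lemma 10.** *Let $1\le a<b<\infty$, and suppose that $\{a<|x-R|<b\}$ contains no nucleus. Then every state satisfies*
$$n\big(\{200a\le|x-R|\le b/200\}\big)[\psi]\le C+O(D).$$

*Proof.* Take $R=0$ and assume that the set is nonempty. Put $A=\{50a\le|x|\le b/50\}$.

For any state $\psi'$, the function
$$\varphi(x)[\psi']+\int_A\frac{\rho_{\psi'}(y)}{|x-y|}\,dy$$
is continuous and subharmonic on $2a\le|x|\le b/2$, where $d(x)\ge|x|/2$. On the two boundary spheres, (26) bounds it by the harmonic function
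$$\frac C{|x|}+D_0(\psi')+\int_A\rho_{\psi'}(y)\Big(\frac{3a}{|x||y|}+\frac3b\Big)dy.$$
By the maximum principle, this bound holds between the spheres too. For $x,y\in A$, the last bracket is at most $6/(50\max(|x|,|y|))$, while $|x-y|\le2\max(|x|,|y|)$. So for $x\in A$,
$$D_0(\psi')-\varphi(x)[\psi']\ge-\frac C{|x|}+\frac14\int_A\frac{\rho_{\psi'}(y)\,dy}{\max(|x|,|y|)}.\tag{28}$$

Let $\chi^2$ be the sum of those $g_j^2$ that are supported in $A$. Then $\chi=1$ on the set in the statement. Put $f=|x|^{1/2}\chi$. By the triangle inequality, $\Gamma f\le\sum_j\Gamma(|x|^{1/2}g_j)$. So (3) and (27) give
$$\sum_i\Gamma f(x_i)[\psi]\lesssim\sum_j2^{-j}n^*(\operatorname{supp}g_j)[\psi]\le C+O(D).$$

Apply (13) with $K=b$, and insert (28) and (12). Symmetrize the pair sum, using $|x|+|y|\ge\max(|x|,|y|)$. This yields
$$\big(bG^2(n_\chi^2-Cn_\chi)\big)[\psi]\le C+O(D).$$
Since $n_f\le bn_\chi$, we have $(1+n_\chi)^{-1}\le bG^2\le2$. The function on the left is therefore at least $n_\chi/2-C$. ∎

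**Proposition 11.** *For every bounded Borel set $\Lambda$ and every state,*
$$n(\Lambda)[\psi]\le Z+CM+O(D).$$

*Proof.* Take $r_0=r_*$. Proposition 9 handles $I$. The set $\{d<2^9\}\setminus I$ is covered by $CM$ balls $B(x,\ell(x))$ with $\ell(x)>r_*$. By (16), each contributes $C+O(D)$. It remains to treat $\{d\ge2^9\}$.

Let $\mathcal R_{-1}$ be the set of nuclei. For $i\ge0$, let $\mathcal R_i$ be a maximal $2^i$-separated subset of $\mathcal R_{i-1}$. Every nucleus is within $2^{i+1}$ of $\mathcal R_i$. Hence $\{d\ge2^9\}$ is covered by the sets
$$S(R,i)=\{x:d(x)\ge2^{i+9},\ |x-R|\le2^{i+11}\},\qquad R\in\mathcal R_i,\ i\ge0.$$

Call $(R,i)$ *crowded* if another point of $\mathcal R_i$ lies within $2^{i+20}$ of $R$. One of these two points is then discarded within the next $21$ levels. Assign $(R,i)$ to that point. Each nucleus is discarded at most once, so by volume packing it is assigned at most $C$ pairs. There are thus at most $CM$ crowded pairs. By (27), each corresponding set contributes $C+O(D)$.

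If $(R,i)$ is not crowded, then $\{2^{i+1}<|x-R|<2^{i+19}\}$ contains no nucleus. Split the uncrowded levels of each $R$ into maximal runs $i_1\le i\le i_2$, where $i_2$ may be infinite. The number of runs is at most $M$ plus the number of crowded pairs. Since $\Lambda$ is bounded, we may truncate the infinite runs. Lemma 10, with $a=2^{i_1+1}$ and $b=2^{i_2+19}$, shows that each run contributes $C+O(D)$. ∎

**Proof of Theorem 1.** By (5) with $\varepsilon/2$, we have $E_N+\varepsilon N\to\infty$ as $N\to\infty$. Let $N_\varepsilon$ minimize this sequence. We first show that $N_\varepsilon\le Z+CM$.

Assume $N=N_\varepsilon\ge1$, and take states in $\mathcal Q_N$ with $D\to0$. Let $f$ be a $1/b$-Lipschitz cutoff equal to $0$ on $B(0,b)$ and to $1$ outside $B(0,2b)$. For large $b$ we have $\varphi\le-\varepsilon/2$ wherever $f\neq0$. So (13) with $K=N$ gives
$$\tfrac\varepsilon2\,n_f[\psi]\le ND+CNb^{-2}.$$
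Combine this with Proposition 11 for $B(0,2b)$. Let $D\to0$ and then $b\to\infty$. We obtain
$$N_\varepsilon\le N_*:=\lfloor Z+CM\rfloor.$$

For every $N$, it follows that $E_N+\varepsilon N\ge E_{N_\varepsilon}\ge E_{N_*}$. Letting $\varepsilon\to0$ shows that $E_N=E_{N_*}$ for all $N\ge N_*$.

Suppose that $H_N$ has a ground state $\Psi$, with $N\ge N_*$. Approximate it in form norm by states $\psi\in\mathcal Q_N$. Since $\mathcal E_0\ge E_N$, we have $D\le H_N[\psi]-E_N+\varepsilon N$. Let $\psi\to\Psi$ and $\varepsilon\to0$ in Proposition 11. Then $n(\Lambda)[\Psi]\le Z+CM$ for every bounded $\Lambda$, so $N\le Z+CM$. ∎

## 7. Proof of Theorem 2

Now $M=1$, $R_1=0$ and $1\le Z\le2c/\pi$. Put $E_\infty=E_{N_*}$, and recall that $N_*\le Z+C$. We record three estimates, valid for all states.

First, $\ell(x)\le\max(|x|,Z^{-1/3})$. So Proposition 9 with $r_0=R$ gives
$$n(B(0,R))[\psi]\le Z-R^{-3}/C+C(1+D)\qquad(Z^{-1/3}\le R\le r_*).\tag{29}$$
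Next, $\varphi(x)[\psi]+\varepsilon$ is subharmonic for $x\neq0$ and is at most $Z/|x|$. By (26) and the maximum principle,
$$\varphi(x)[\psi]+\varepsilon\le(CR^{-4}+\varepsilon+D)\frac R{|x|}\qquad(R\le1,\ |x|\ge R).\tag{30}$$
Averaging over the sphere $|x|=R$ gives
$$Z-\int\rho_\psi(y)\min(1,R/|y|)\,dy\le CR^{-3}+R(\varepsilon+D)\qquad(R\le1).\tag{31}$$
Since $\mathcal E_0\to E_\infty$ as $\varepsilon\to0$, these estimates also hold for $\varepsilon=0$, with $D=H_N[\psi]-E_\infty$.

*Step 1: the number $N_\varepsilon$.* Let $\varepsilon\ge1$ and $R=\varepsilon^{-1/4}$. Take states with $N_\varepsilon$ electrons and $D\to0$. By (31),
$$Z-N_\varepsilon\le C\varepsilon^{3/4}.\tag{32}$$
By (30), every state $\psi'$ satisfies $\varphi(y)[\psi']\le D_0(\psi')-\varepsilon/2$ for $|y|\ge R'$, where $R'$ is a large universal multiple of $R$.

Let $f^2$ be the sum of those $g_j^2$ that are supported in $\{|y|\ge R'\}$. By (3) and (27), $\sum_i\Gamma f(x_i)[\psi]\le CR^{-5}+o(1)$. So (13) with $K=N_\varepsilon$ gives $n_f[\psi]\le C\varepsilon^{1/4}+o(1)$; this is trivial if $N_\varepsilon=0$. Since $f=1$ outside $B(0,4R')$, adding (29) for that ball yields
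$$Z-N_\varepsilon\ge\varepsilon^{3/4}/C\qquad(C\le\varepsilon\le Z^{4/3}).\tag{33}$$

*Step 2: ionization energies.* Take $\varepsilon$ to be a large universal multiple of $m^{4/3}$. If $\varepsilon\le Z^{4/3}$, then $N_\varepsilon\le Z-m$ by (33). Using (32), we get
$$E_{Z-m}-E_\infty\le E_{N_\varepsilon}-E_{N_*}\le\varepsilon(N_*-N_\varepsilon)\lesssim m^{7/3}.$$
Otherwise $Z\lesssim m$. Lemma 3 with $t=Z^{-1/3}$ and $\lambda=t^{-2}$ then gives
$$E_{Z-m}-E_\infty\le-E_{N_*}\lesssim Z^{7/3}+N_*Z^{4/3}\lesssim m^{7/3}.$$
This proves the upper bound. It also gives $E_Z-E_\infty\le E_{Z-1}-E_\infty\le C$.

For $m$ larger than a universal constant, take $\varepsilon\ge1$ to be a small universal multiple of $m^{4/3}$. Then $N_\varepsilon\ge Z-m/2$ by (32), so
$$E_{Z-m}\ge E_{N_\varepsilon}+\varepsilon m/2\ge E_Z-C+\varepsilon m/2.$$
This is the lower bound for large $m$. For the remaining $m$, it suffices to show that $E_{Z-1}-E_Z\ge1/C$.

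*Step 3: the first ionization energy.* From now on $\varepsilon=0$. Let $\psi$ be a state with $N\in\{Z-1,Z\}$ electrons and energy at most $E_N+1$. Then $D\le C$, and (31) gives
$$n(\{|x|\ge2R\})[\psi]\lesssim R^{-3}\qquad(R\le1).\tag{34}$$
By (1) and $Z\le c$, we have $Z\,P(|h|>2)\le C$. Hence $n^*(\{|x|\ge4\})[\psi]\le C$. So if $R\ge4$ and $f$ is $C/R$-Lipschitz and vanishes on $B(0,R)$, then
$$\sum_i\Gamma f(x_i)[\psi]\lesssim R^{-2}.\tag{35}$$

Take $N=Z-1$ and $H_N[\psi]\le E_{Z-1}+\delta$, with $\delta\le1$. Given $L\ge4$, (34) and the pigeonhole principle provide $R\in[L,CL]$ with $n(\{R\le|x|<4R\})[\psi]\le\frac12$.

Use (18) with a cutoff supported in this shell and equal to $1$ on $\{2R\le|x|\le3R\}$. Then $\psi_1$ has no electron in the smaller shell and $\|\psi_1\|^2\ge\frac12$. By (2) and (35),
$$(H_{Z-1}-E_{Z-1})[\psi_1]\le\delta+CR^{-2}.$$
Add one electron in a radial orbital supported in the smaller shell, with kinetic energy at most $CR^{-2}$. By Newton's theorem,
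$$E_Z\le E_{Z-1}+2\delta+CR^{-2}-\frac1{3R}.$$
Choose $L$ large and universal, and let $\delta\to0$. This gives $E_{Z-1}-E_Z\ge1/C$.

*Step 4: the density.* Approximate a ground state of $H_Z$ in form norm by states $\psi$. They eventually satisfy $D\le C$.

The lower bound in Theorem 2 follows from (29) at the radius $\max(R,Z^{-1/3})$. It is trivial if that radius exceeds $r_*$. For $R$ below any fixed constant, the upper bound follows from (34).

For large $R$, note that the proof of (13) uses nonnegativity of the excess energy only in the $N$-electron sector. For $N=Z$ it therefore holds with $D'=(H-E_Z)[\,\cdot\,]$ in place of $D$. Every state $\psi'$ with $Z-1$ electrons has $D'(\psi')\ge1/C$ by Step 3. Thus (30) at radius $1$ gives
$$\varphi(y)[\psi']\le\frac{CD'(\psi')}{|y|}\le\frac12D'(\psi')\qquad(|y|\ge C).$$
Apply (13) with $K=Z$ and a cutoff $f$ equal to $0$ on $B(0,R)$ and to $1$ outside $B(0,2R)$. By (35),
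$$n_f[\psi]\lesssim Z\big(H_Z[\psi]-E_Z\big)+R^{-2}.$$
Passing to the ground state completes the proof. ∎
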